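\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\wal}{\operatorname{wal}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}^s_q}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{On explicit binary measurements and optimal recovery of Besov functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the recovery in $L^p$ of a $d$-variate function with smoothness $s$ in $L^q$, where $1\le q<p\le 2$, from $m$ linear measurements. Random measurements attain the optimal rate $m^{-s/d}$. For $p<2$ we attain it with $\pm1$-valued masks constructed in deterministic polynomial time, for every $s$ above the threshold that also limits arbitrary measurements. For $p=2$ we lose a power of $\log m$. We also give explicit Walsh and Fourier sampling patterns that lose only a power of $\log m$ for $p<2$. For Walsh functions such a loss is unavoidable. The underlying finite-dimensional results give explicit subspaces of $\ell_1^N$ with proportional dimension and polylogarithmic distortion, and explicit sets of $O(kN^\varepsilon)$ rows of the discrete Fourier matrix that suffice for compressed sensing of $k$-sparse vectors.
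\end{abstract}

\keywords{Binary measurements, Walsh functions, Generalized sampling, Gelfand widths, Deterministic compressed sensing, Dispersers}

\maketitle

\section{Introduction}

An imaging device returns finitely many numbers, and each of them takes time to acquire. In magnetic resonance imaging these numbers are Fourier coefficients. In single-pixel cameras and in fluorescence microscopy they are correlations with on-off masks. If the object is uniformly smooth, it is enough to measure at a coarse resolution and to apply generalized sampling \cite{AH}. Hansen and Thesing \cite{HT} showed that this works for binary measurements with a constant amount of oversampling. Images with edges are smooth only in a weak integral sense, and for them coarse measurements are no longer optimal. Kashin \cite{Kas} discovered that random measurements do better, and compressed sensing \cite{Don} builds on this fact. It is an old question whether the randomness can be removed.

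We use the following model. Let $Q=[0,1)^d$, fix an integer $\ell>s>0$, and let $\omega_\ell$ be the modulus of smoothness of order $\ell$. The signals form the Besov ball
\[
\B=\{f\in L^q(Q):\ \|f\|_q\le1,\ \ \omega_\ell(f,\tau)_q\le\tau^s\text{ for all }\tau>0\}.
\]
It contains a multiple of the unit ball of every Sobolev or Besov space with parameters $s$ and $q$, and of $BV$ if $s=q=1$. A \emph{method} chooses functions $g_1,\dots,g_m$ in advance and computes an approximation $\tilde f$ from the samples $\langle f,g_i\rangle$. Its \emph{error} is $\sup_{f\in\B}\|f-\tilde f\|_p$. We call $g_i$ a \emph{binary mask} if it takes only the values $\pm1$. A family of measurements is \emph{explicit} if a deterministic algorithm writes it down in time polynomial in $m$, with the other parameters fixed. A matrix with $N$ columns is explicit if this takes time polynomial in $N$.

Throughout we assume
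\begin{equation}\label{eq:range}
1\le q<p\le2,\qquad \frac sd>\sigma:=\frac{1/q-1/p}{2/q-1}.
\end{equation}
In this range the $m$ lowest frequencies give an error of order $m^{-s/d+1/q-1/p}$. The best possible error, which is governed by the Gelfand width, has order $m^{-s/d}$. For $s/d<\sigma$ no linear measurements attain this rate; see \cite{Vyb}. The problem that we address is to attain it with explicit measurements.

\subsection{Relation to earlier work and what is new}
The known optimal measurements in the range \eqref{eq:range} come from probabilistic arguments. The lack of explicit ones is pointed out in \cite{Sie}. The existing recovery guarantees for subsampled Fourier measurements \cite{ABK,Sie} and Walsh measurements \cite{AAH,TH} of such signals also use random multilevel patterns.

On the finite-dimensional side, the following results are the closest that we know. Guruswami, Lee and Razborov \cite{GLR} construct subspaces of $\ell_1^N$ with proportional dimension and Euclidean distortion $(\log N)^{O(\log\log\log N)}$. For $p<2$, Karnin \cite{Kar} constructs subspaces of codimension $\varepsilon N$ on which the normalised $\ell_p$ and $\ell_1$ norms agree up to a factor polynomial in $1/\varepsilon$. His result would give the rate $m^{-s/d}$ once $s$ exceeds a threshold determined by the degree of this polynomial. For $k$-sparse recovery with an $\ell_1/\ell_1$ guarantee there are explicit matrices with $k2^{(\log\log N)^{O(1)}}$ rows \cite{BGIKS}, and explicit sets of $k^{1+\alpha}(\log N)^{O(1)}$ Hadamard rows \cite{CI}. The deterministic Fourier schemes in \cite{Iw,LN} use about $k^2$ samples. Explicit restricted isometries with $m$ rows have recently reached the order $k=m^{2/3-o(1)}$ \cite{KM}. We improve the dependence on $\varepsilon$ in \cite{Kar} to the optimal power, up to a power of $\log(2/\varepsilon)$. We also make the distortion in \cite{GLR} polylogarithmic, and we reduce the number of explicit Fourier samples to $O(kN^\varepsilon)$. We make no claim about restricted isometries.

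The link between binary data and smooth functions comes from \cite{HT}. There a scaling function is cut into pieces that each occupy one dyadic cell. The Walsh transform of a combination of translates of a piece is then a Walsh polynomial times the transform of that piece, and a fixed oversampling factor suffices at all scales. In \cite{HT} this is used with complete low-frequency data. We use it to subsample the Walsh polynomial while keeping the first few Walsh coefficients of the piece. This separates the scales exactly, for every $s$. The budget is then divided among the scales as in Maiorov's discretisation technique \cite{Mai}.

At a single scale we hash the coordinates into buckets and take incoherent measurements inside each bucket. Related designs appear in Indyk's selectors \cite{I02} and embeddings \cite{I07}, and in \cite{GLR}. The coherence inequality that we use is standard \cite{NNW}, and the relation between linear hashing and Hadamard rows is used in \cite{CI}. Two steps are new. First, we bound the $t$-th largest entry of a null vector separately for each $t$, with about $t$ buckets and coherence about $\sqrt{t/m}$, so that no loss accumulates over different $t$. Second, we construct hash families that can be realised with the characters of a cyclic group.

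\subsection{Main Theorems}
Logarithms are to base $2$. In the first two theorems, $c,C>0$ depend only on $s,\ell,d,p,q$.

\begin{theorem}\label{thm:binary}
Assume \eqref{eq:range}. For every $m\ge2$ there is a method that uses at most $m$ explicit binary masks and has error at most
\[
Cm^{-s/d}\quad\text{if }p<2,\qquad\qquad Cm^{-s/d}(\log m)^{C}\quad\text{if }p=2 .
\]
Every method with $m$ linear measurements has error at least $cm^{-s/d}$.
\end{theorem}

\begin{theorem}\label{thm:char}
Assume \eqref{eq:range} and let $\varepsilon>0$. For every $m\ge2$ there is a method that uses an explicit set of at most $m$ Walsh functions and has error at most
\[
Cm^{-s/d}(\log m)^{C}\quad\text{if }p<2,\qquad\qquad C_\varepsilon m^{-s/d+\varepsilon}\quad\text{if }p=2 .
\]
The same bounds hold for an explicit set of at most $m$ Fourier coefficients, on the periodic version of $\B$. Every method with $m$ Walsh functions has error at least $cm^{-s/d}(\log m)^{1/q-1/p}$.
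\end{theorem}

Both theorems rest on a statement about vectors. For $x\in\mathbb C^N$, let $x_t^*$ be the $t$-th largest of the moduli of its entries.

\begin{theorem}\label{thm:discrete}
Let $N\ge2$ and let $0<m\le N$ be real.
\begin{enumerate}
\item[(a)] If $N$ is a power of two, there is an explicit matrix with entries in $\{0,\pm1\}$ and at most $m$ rows whose null vectors satisfy
\[
x_t^*\le C\Big(\log\frac{2N}{t}\Big)^{c_0}\frac{\|x\|_1}{\sqrt{tm}},\qquad 1\le t\le N .
\]
Here $C$ and $c_0$ are absolute constants.
\item[(b)] Let $G$ be a group of order $N$ that is either $\F_2^n$ or cyclic, and suppose that no prime factor of $N$ exceeds $P$. For every $\alpha>0$ there is an explicit set of at most $m$ characters of $G$ such that every $x\in\mathbb C^G$ annihilated by them satisfies
\[
x_t^*\le C(\log 2N)^{C}\Big(\frac Nt\Big)^{\alpha}\frac{\|x\|_1}{\sqrt{tm}},\qquad 1\le t\le N .
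\]
Here $C$ depends only on $\alpha$ and $P$.
\end{enumerate}
\end{theorem}

\section{Walsh functions - Building the Masks}

\subsection{Defining Walsh functions}
For an integer $\xi=\sum_{i\ge0}\xi_i2^i$ and a point $y=\sum_{i\ge0}y_i2^{-i-1}\in[0,1)$, both written in binary, let
\[
\wal_\xi(y)=(-1)^{\sum_i\xi_iy_i}.
\]
This is the Paley ordering. The sequency ordering lists the same functions in a different order. For $\xi\in\mathbb N_0^d$ we take tensor products. The functions $\wal_\xi$ with $\xi\in\{0,\dots,2^j-1\}^d$ span the space $\cS_j$ of functions that are constant on the dyadic cubes of side $2^{-j}$. We call these cubes the \emph{cells of level $j$}.

\subsection{Factorisation over cells}
There are $N=2^{jd}$ cells of level $j$. We label a cell $I_z$ by the vector $z\in\F_2^{jd}$ formed by the first $j$ digits of each coordinate of its points. For $y\in I_z$, let $y'\in Q$ be the fractional part of $2^jy$. Given a vector $a$ indexed by $\F_2^{jd}$ and a function $\phi$ on $Q$, define
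\[
(a\otimes\phi)(y)=a(z)\,\phi(y'),\qquad y\in I_z .
\]
Thus $a\otimes\phi$ is a combination of translates of a piece that occupies one cell. We write $|a|_p=N^{-1/p}\|a\|_p$ for the normalised norm. A change of variables gives
\begin{equation}\label{eq:tensor}
\langle a\otimes\phi,b\otimes\psi\rangle=\Big(\frac1N\sum_za(z)b(z)\Big)\langle\phi,\psi\rangle,\qquad \|a\otimes\phi\|_p=|a|_p\|\phi\|_p .
\end{equation}
Identify $\xi\in\{0,\dots,2^j-1\}^d$ with its digit vector, and let $\chi_\xi(z)=(-1)^{\xi\cdot z}$. Splitting the digits of $y$ after position $j$ shows that
\begin{equation}\label{eq:factor}
\wal_{\xi+2^jh}=\chi_\xi\otimes\wal_h,\qquad h\in\mathbb N_0^d .
\end{equation}
Together, \eqref{eq:tensor} and \eqref{eq:factor} are the factorisation from \cite{HT}.

\section{Piecewise polynomials - The Reconstruction Spaces}

\subsection{Generalized sampling on cells}
Let $\cR_j$ be the space of functions that are, on each cell of level $j$, polynomials of degree less than $\ell$ in each variable. Whitney's estimate \cite{DP} gives
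\begin{equation}\label{eq:whitney}
\operatorname{dist}_{L^q}(f,\cR_j)\lesssim 2^{-js},\qquad f\in\B .
\end{equation}
The notation $\lesssim$ hides constants that depend only on fixed parameters.

Fix $\kappa$ with $2^\kappa\ge\ell$. A real polynomial of degree less than $\ell$ with mean zero on $\ell$ disjoint intervals has $\ell$ zeros, so it vanishes. Taking tensor products, we see that the orthogonal projection $P_{\cS_\kappa}$ is injective on $\cR_0$. Let $G_0f$ be the $g\in\cR_0$ that minimises $\|P_{\cS_\kappa}(f-g)\|_2$. Then $G_0$ is a linear projection onto $\cR_0$, and it is bounded from $L^1$ to $L^\infty$.

Let $G_j$ apply $G_0$ on every cell of level $j$. It is a projection onto $\cR_j$, it is bounded on $L^q$ uniformly in $j$, and $G_jf$ depends only on $P_{\cS_{j+\kappa}}f$. This is the linear stable sampling rate for the spaces $\cR_j$. By \eqref{eq:whitney}, $\|f-G_jf\|_q\lesssim2^{-js}$ on $\B$.

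\subsection{Separating the scales}
Fix a basis $(\phi_\nu)$ of $\cR_1$ and let $H=\{0,\dots,2^{\kappa+1}-1\}^d$. Put $\gamma=1/q-1/p$, and note that $\gamma\le\sigma<s/d$.

\begin{lemma}\label{lem:scales}
Let $f\in\B$ and $u_j=(G_{j+1}-G_j)f$. Then $u_j=\sum_\nu x_{j,\nu}\otimes\phi_\nu$, where the vectors $x_{j,\nu}$ are indexed by $\F_2^{jd}$ and have the following properties.
\begin{enumerate}
\item[(i)] $|x_{j,\nu}|_q\lesssim2^{-js}$.
\item[(ii)] For every vector $a$, the number $\sum_za(z)x_{j,\nu}(z)$ is a fixed linear combination of the samples $\langle f,a\otimes\wal_h\rangle$, $h\in H$.
\end{enumerate}
Moreover, $\|u_j\|_p\lesssim2^{-j(s-d\gamma)}$, and $f=G_Jf+\sum_{j\ge J}u_j$ in $L^p$ for every $J$.
\end{lemma}

\begin{proof}
The operator $G_1-G_0$ maps into $\cR_1$ and depends only on the Walsh coefficients with index in $H$. Hence there are numbers $b_{\nu,h}$ such that
\[
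(G_1-G_0)g=\sum_\nu\Big(\sum_{h\in H}b_{\nu,h}\langle g,\wal_h\rangle\Big)\phi_\nu .
\]
Applying this on each cell of level $j$ gives the representation of $u_j$, together with
\[
2^{-jd}\sum_za(z)x_{j,\nu}(z)=\sum_{h\in H}b_{\nu,h}\langle f,a\otimes\wal_h\rangle .
\]
This is (ii). All norms on $\cR_1$ are equivalent, so $|x_{j,\nu}|_q\lesssim\|u_j\|_q\lesssim2^{-js}$, which is (i). The bound on $\|u_j\|_p$ follows from $|x|_p\le2^{jd\gamma}|x|_q$. The series therefore converges in $L^p$. Its sum is $f$ because $G_jf\to f$ in $L^q$.
\end{proof}

\section{The main theorems and their proofs}

We prove Theorem \ref{thm:discrete} first and then apply it at each scale.

\subsection{Lemmas about spreading families}
Let $G$ be a finite abelian group of order $N\ge2$. A function $g$ on $G$, used as a row, measures $\sum_zg(z)x(z)$.

\begin{definition}
A \emph{bank} consists of finitely many functions on $G$, called its rows, and of functions $\varphi_w\colon G\to[0,1]$, $w\in G$, that lie in the span of the rows and satisfy $\varphi_w(w)=1$. The bank \emph{separates} $S\subset G$ with constant $\lambda$ if there is a non-empty $S'\subset S$ such that
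\[
\sum_{w\in S'}\varphi_w(z)\le\lambda|S'|\qquad\text{for all }z\in G .
\]
For $L\ge1$, a family of banks is \emph{$(t,L)$-spreading} if it has at most $L$ members, each member has at most $Lt$ rows, and every set of size $t$ is separated with constant $L/t$ by some member.
\end{definition}

The basic example comes from a map $h$ defined on $G$. The rows are the indicators of the fibres of $h$, and $\varphi_w$ is the indicator of the fibre through $w$. Choosing one point of $S$ in each fibre that meets $S$ shows that this bank separates $S$ with constant $1/|h(S)|$. If $G=\F_2^n$ and $h$ is linear, the rows can be replaced by the same number of characters, namely those that are trivial on $\ker h$.

The next lemma is the usual derandomised choice of a set with small bias; compare \cite{WX}.

\begin{lemma}\label{lem:bias}
For $1\le T\le N$ there are explicit characters $\chi_1,\dots,\chi_T$ such that $\psi=T^{-1}\sum_i\operatorname{Re}\chi_i$ satisfies $|\psi(z)|\lesssim\sqrt{\log(2N)/T}$ for all $z\ne0$.
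\end{lemma}

\begin{proof}
For $z\neq0$ and a uniformly random character $\chi$, the variable $\operatorname{Re}\chi(z)$ lies in $[-1,1]$ and has mean zero. Hence $\mathbb E\,e^{\pm\lambda\operatorname{Re}\chi(z)}\le e^{\lambda^2/2}$. Choose the characters one at a time, each minimising
\[
\Phi=\sum_{z\ne0}\sum_\pm\exp\Big(\pm\lambda\sum_i\operatorname{Re}\chi_i(z)\Big).
\]
At the end $\Phi\le2Ne^{T\lambda^2/2}$. Taking $\lambda=\sqrt{2\ln(2N)/T}$ gives the claim. It suffices to minimise up to a factor $1+1/T$ at each step, so polynomially many digits are enough.
\end{proof}

\begin{lemma}\label{lem:one}
Suppose that an explicit $(t,L)$-spreading family is given, and let $0<\mu\le N$. Then there is an explicit matrix with at most $\mu$ rows, each a product of a character and a row of a bank, whose null vectors satisfy
\[
x_t^*\lesssim L^2\sqrt{\log 2N}\,\frac{\|x\|_1}{\sqrt{t\mu}} .
\]
\end{lemma}

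\begin{proof}
Let $T=\lfloor\mu/(2L^2t)\rfloor$. If $T=0$, we take no rows and use $x_t^*\le\|x\|_1/t\le\sqrt2L\|x\|_1/\sqrt{t\mu}$.

Otherwise, multiply every row of every bank by each of the characters $\chi_i$ and $\overline{\chi_i}$ from Lemma \ref{lem:bias}. This gives at most $2TL^2t\le\mu$ rows. Since $T\ge\mu/(4L^2t)$, we have
\[
\beta:=\max_{z\ne0}|\psi(z)|\lesssim L\sqrt{t\log(2N)/\mu}.
\]
Let $x$ be a null vector. For every bank, every $w$ and each of these characters $\chi$, we have $\sum_zx(z)\varphi_w(z)\chi(z)=0$. Multiplying by $\overline{\chi(w)}$ and averaging over $\chi$ gives $\sum_zx(z)\varphi_w(z)\psi(z-w)=0$. The term $z=w$ equals $x(w)$. Therefore
\[
|x(w)|\le\beta\sum_z\varphi_w(z)|x(z)| .
\]
Let $S$ index the $t$ largest entries of $x$, and choose a bank that separates $S$ with constant $L/t$. Summing over $w\in S'$ yields $|S'|x_t^*\le\beta(L/t)|S'|\|x\|_1$, which is the claim.
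\end{proof}

\subsection{Lemmas about binary matrices}
We use two published constructions.

\begin{theorem}[Ta-Shma, Umans and Zuckerman \cite{TUZ}]\label{thm:tuz}
There is an absolute constant $c_1$ with the following property. For all $n\ge1$ and every power of two $t\le2^n$, there is a map $\Gamma\colon\F_2^n\times\{1,\dots,D\}\to\{1,\dots,M\}$, computable in time polynomial in $n$, such that $D\le(2n)^{c_1}$, $M\ge tD/(2n)^{c_1}$, and
\[
|\Gamma(S\times\{1,\dots,D\})|\ge M/2\qquad\text{whenever }|S|\ge t .
\]
\end{theorem}

This is their disperser with seed length and entropy loss $O(\log n)$. When $tD\le(2n)^{c_1}$ one may take $M=1$. The conclusion forces $M\le2tD$, and it shows that $|\Gamma(S,y)|\ge M/(2D)$ for some $y$. Hence the maps $\Gamma(\cdot,y)$ give an explicit $(t,2(2n)^{c_1})$-spreading family.

The second construction is the Margulis--Gabber--Galil expander \cite[Section 8]{HLW}. For every $v$ it is an explicit $8$-regular multigraph on $v^2$ vertices whose non-trivial eigenvalues have modulus at most $5\sqrt2$. Its twelfth power has degree $2^{36}$, and its non-trivial normalised eigenvalues have modulus at most $1/4$.

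We use the hitting property of expander walks \cite{AKS} to replace $\log N$ by $\log(N/t)$. This is what removes the logarithm from Theorem \ref{thm:binary} when $p<2$.

\begin{lemma}\label{lem:walk}
Let $N=2^n$, let $t=2^{n-\Delta}$ with an integer $0\le\Delta\le n$, and let $0<\mu\le N$. There is an explicit matrix with entries in $\{0,\pm1\}$ and at most $\mu$ rows whose null vectors satisfy
\[
x_t^*\lesssim(\Delta+1)^{2c_1+3/2}\frac{\|x\|_1}{\sqrt{t\mu}} .
\]
\end{lemma}

\begin{proof}
Padding vectors with $N$ zeros increases both $n$ and $\Delta$ by one, so we may assume that $n$ is even. Put $D=\Delta+3$ and $B=2^{36(D-1)}$. If $B\ge N$, then $n\lesssim\Delta+1$, and Lemma \ref{lem:one} with Theorem \ref{thm:tuz} gives the claim.

Otherwise $N/B$ is a power of four. Take the expander of degree $2^{36}$ on $N/B$ vertices. It has exactly $N$ walks with $D$ vertices, and we identify them with the coordinates of $x$. For $1\le i\le D$ and a vertex $v$, let the \emph{block} $(i,v)$ be the set of walks whose $i$-th vertex is $v$. Each block has $B$ elements, and for fixed $i$ the blocks partition the coordinates.

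Let $\tau$ be the power of two with $2^{-\Delta}B/(4D)<\tau\le2^{-\Delta}B/(2D)$. Note that $\tau\ge1$. Identify each block with $\F_2^{\log B}$. On it, apply Lemma \ref{lem:one} and Theorem \ref{thm:tuz} with the parameter $\tau$ and the budget $\mu'=\mu B/(DN)$. This uses at most $\mu$ rows in total. The restriction $y$ of a null vector $x$ to any block satisfies
\begin{equation}\label{eq:block}
y_\tau^*\le\Lambda\frac{\|y\|_1}{\sqrt{\tau\mu'}},\qquad \Lambda\lesssim(\Delta+1)^{2c_1+1/2}.
\end{equation}

Let $S$ index the $t$ largest entries of $x$. Let $T_i$ be the set of vertices $v$ for which the block $(i,v)$ contains at least $\tau$ elements of $S$. For each $i$, at most $\tau N/B\le t/(2D)$ walks of $S$ have their $i$-th vertex outside $T_i$. So at least $t/2$ walks have their $i$-th vertex in $T_i$ for all $i$.

Suppose that every $T_i$ has density at most $1/4$. Let $W$ be the normalised adjacency matrix and $P_i$ the coordinate projection onto $T_i$. The matrix $W$ is the projection onto the constants plus an operator of norm at most $1/4$, so $\|P_iWP_{i+1}\|\le1/4+1/4$. The number of walks just described is then at most
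\[
N\|P_1WP_2W\cdots WP_D\|\le N2^{-(D-1)}=t/4,
\]
which is a contradiction. Hence $|T_i|\ge N/(4B)$ for some $i$.

On each block $(i,v)$ with $v\in T_i$ we have $y_\tau^*\ge x_t^*$. Also $\sqrt{\tau\mu'}\ge B\sqrt{t\mu}/(2DN)$. Summing \eqref{eq:block} over these disjoint blocks gives $\|x\|_1\ge x_t^*\sqrt{t\mu}/(8D\Lambda)$.
\end{proof}

\subsection{Lemmas about characters}
Now let $G$ be as in Theorem \ref{thm:discrete}(b), and write $N=P_1\cdots P_n$ with primes $P_i\le P$. We regard the elements of $G$ as strings of $n$ digits, where the $i$-th digit takes $P_i$ values. For $\F_2^n$ the digits are the coordinates. For $\Z/N\Z$ they are the mixed radix digits, with the least significant first. Put $N_i=P_1\cdots P_i$.

Fix integers $r\ge1$ and $1\le t\le N$, and set
\[
\Delta=\log\frac Nt,\qquad\theta=(n+1)^{-r},\qquad\eta=\frac{\theta\,2^{-\Delta/r}}{2rP}.
\]
A choice of \emph{cuts} $0=i_0\le i_1\le\dots\le i_r=n$ divides a string into $r$ \emph{segments}. The $b$-th segment has $R_b=N_{i_b}/N_{i_{b-1}}$ possible values. The next lemma follows the block-source arguments of \cite{NZ,SSZ}.

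\begin{lemma}\label{lem:tree}
For every $S\subset G$ of size $t$ there are cuts and a random element $X$ of $S$ with the following property. For each $b$, conditionally on the first $b-1$ segments of $X$, the $b$-th segment is uniform on a set of at least $\eta R_b$ values.
\end{lemma}

\begin{proof}
Let $\nu(w)$ be the number of elements of $S$ with prefix $w$. For $z\in S$ put $d_i=\log(N_i\,\nu(z_1\dots z_i)/t)$. Then $d_0=0$, $d_n=\Delta$ and $d_i-d_{i-1}\le\log P$. For $0<b<r$, let $i_b$ be the first index with $d_{i_b}\ge b\Delta/r$. Then $d_{i_b}-d_{i_{b-1}}\le\Delta/r+\log P$ for $1\le b\le r$. So the prefixes $w$ and $w'$ of $z$ with lengths $i_{b-1}$ and $i_b$ satisfy
\begin{equation}\label{eq:child}
\nu(w')\le P2^{\Delta/r}\nu(w)/R_b .
\end{equation}
There are at most $1/\theta$ choices of cuts. Keep a subset of $S$ of size at least $\theta t$ whose elements all have the same cuts.

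For $b=r,r-1,\dots,1$ in turn, consider the prefixes $w$ consisting of $b-1$ segments. If the remaining elements with prefix $w$ have fewer than $\eta R_b$ different $b$-th segments, delete all of them. By \eqref{eq:child}, this removes at most $\eta P2^{\Delta/r}\nu(w)=\theta\nu(w)/(2r)$ elements. Each step therefore removes at most $\theta t/(2r)$ elements, and a non-empty set survives.

Later steps delete whole classes defined by shorter prefixes. So every surviving prefix of $b-1$ segments still has at least $\eta R_b$ continuations. Define $X$ by choosing each segment uniformly among the surviving continuations.
\end{proof}

\begin{lemma}\label{lem:char}
There is an explicit $(t,L)$-spreading family whose rows are characters of $G$, with
\[
L\le C(\log2N)^{C}(N/t)^{1/r},\qquad C=C(r,P).
\]
\end{lemma}

\begin{proof}
Let $K$ be the power of two with $4Pn/\eta\le K<8Pn/\eta$. Then $K\lesssim n^{r+1}(N/t)^{1/r}$. Fix cuts and put $M_b=\lceil R_b/K\rceil$. For each $y$ in an index set of size at most $2K\log N$, we shall construct a map $h^y=(h^y_1,\dots,h^y_r)$ on $G$ and a bank of characters with three properties.
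\begin{enumerate}
\item[(i)] The component $h_b^y$ depends only on the first $b$ segments.
\item[(ii)] The bank has at most $\prod_b2M_b$ rows, and it separates every non-empty $S$ with constant $7^r/|h^y(S)|$.
\item[(iii)] Fix the first $b-1$ segments and a set $A$ of at least $\eta R_b$ values of the $b$-th segment. The probability that two independent uniform elements of $A$ give the same value of $h_b^y$, averaged over $y$, is at most $6/M_b$.
\end{enumerate}

\emph{Step 1: these properties suffice.} Given $S$ of size $t$, take the cuts and the element $X$ from Lemma \ref{lem:tree}. Let $X_{<b}$ denote its first $b-1$ segments. The Shannon entropy $\mathsf H$ is at least minus the logarithm of the collision probability. The chain rule, (i), (iii) and Jensen's inequality therefore give
\[
\mathbb E_y\,\mathsf H(h^y(X))\ge\sum_b\mathbb E_y\,\mathsf H\big(h_b^y(X)\,\big|\,X_{<b}\big)\ge\sum_b\log\frac{M_b}6 .
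\]
Hence some $y$ satisfies
\[
t\ge|h^y(S)|\ge6^{-r}\prod_bM_b\ge\frac N{(6K)^r}\gtrsim\frac t{n^{r(r+1)}} .
\]
Let the family consist of the banks for all $y$ and all cuts with $\prod_bM_b\le6^rt$. It has at most $2(n+1)^rK\log N$ members, each with at most $12^rt$ rows. By (ii) and the last display it is $(t,L)$-spreading, with $L$ as stated.

In the next two steps we drop the index $b$. We write $\hat A(\zeta)$ for the mean over $A$ of the character $\zeta$ of the group of segment values. Parseval's identity gives
\begin{equation}\label{eq:parseval}
\sum_\zeta|\hat A(\zeta)|^2=R/|A|\le1/\eta .
\end{equation}

\emph{Step 2: the group $\F_2^n$.} The segment lies in $\F_2^{n'}$, where $R=2^{n'}$. For $y$ in the field $\F_K$, consider, as in \cite{AGHP}, the subspace
\[
\{(\operatorname{Tr}(y^iv))_{0\le i<n'}:\ v\in\F_K\}\subset\F_2^{n'} .
\]
Enlarge it to a subspace $V_y$ with exactly $\min(K,R)$ elements. Let $h_b^y$ be the segment modulo $V_y$, which takes $M$ values. Then $h^y$ is linear, and its bank of characters satisfies (i) and (ii). A vector $\zeta\neq0$ can be orthogonal to $V_y$ only if $\sum_i\zeta_iy^i=0$. This happens for fewer than $n$ values of $y$. The collision probability equals $M^{-1}\sum_{\zeta\perp V_y}|\hat A(\zeta)|^2$. By \eqref{eq:parseval}, its average is at most $(1+n/(K\eta))/M\le2/M$.

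\emph{Step 3: the group $\Z/N\Z$.} Say that a unit $\xi$ modulo $R$ \emph{covers} $\zeta\ne0$ if $\zeta\equiv j\xi$ for some $0<|j|<M$. Such $j$ satisfy $|j|<R/K$. Let $g=\gcd(\zeta,R)$. For a random unit $\xi$, the residue $\zeta\xi^{-1}$ is uniform among the residues whose greatest common divisor with $R$ is $g$. There are at least $R/(gP)$ of these, because $\prod_{i=2}^P(1-1/i)=1/P$. At most $2R/(gK)$ of them have a representative with $0<|j|<R/K$. So a random unit covers $\zeta$ with probability at most $2P/K$.

Choose units $\xi_1,\dots,\xi_T$, where $T=\lceil K\log N\rceil$, one at a time. At each step minimise $\sum_{\zeta\ne0}2^{e(\zeta)}$, where $e(\zeta)$ counts the chosen units that cover $\zeta$. The final sum is at most $N(1+2P/K)^T$. Hence
\begin{equation}\label{eq:cover}
e(\zeta)\le\log N+3PT/K\le4PT/K .
\end{equation}

For $1\le y\le T$, define
\[
\vartheta_b(z)=\xi_yz/N_{i_b}\bmod1\in[0,1),\qquad h_b^y(z)=\lfloor2M_b\vartheta_b(z)\rfloor ,
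\]
where $\xi_y$ is taken from the list for segment $b$. Later segments contribute only integers to $\xi_yz/N_{i_b}$, so (i) holds. When the earlier segments are fixed, $\vartheta_b$ equals $\xi_yZ/R$ plus a constant, where $Z$ is the value of the $b$-th segment.

Let $F_M(u)=M^{-1}\sum_{|j|<M}(1-|j|/M)e^{2\pi iju}$ be the normalised Fej\'er kernel, and let $\|u\|$ be the distance from $u$ to $\Z$. Then $F_M(0)=1$ and $0\le F_M(u)\le\min\{1,(2M\|u\|)^{-2}\}$. Moreover, $F_M(u)\ge1/3$ for $\|u\|\le1/(2M)$. Consequently the collision probability is at most
\[
3\,\mathbb E\,F_M\Big(\frac{\xi_y(Z-Z')}R\Big)\le\frac3M\Big(1+\sum_{0<|j|<M}|\hat A(j\xi_y)|^2\Big).
\]
The residues $j\xi_y$ in this sum are distinct and non-zero. By \eqref{eq:parseval} and \eqref{eq:cover}, the average over $y$ is at most $(3/M)(1+4P/(K\eta))\le6/M$. This is (iii).

The rows of the bank are the characters $\exp(2\pi i\sum_bj_b\vartheta_b(z))$ with $|j_b|<M_b$, and we put
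\[
\varphi_w(z)=\prod_bF_{M_b}\big(\vartheta_b(z)-\vartheta_b(w)\big).
\]
Let $S'$ contain one point of $S$ for each value in $h^y(S)$. The suprema of any translate of $F_M$ over the $2M$ intervals $[i/(2M),(i+1)/(2M))$ add up to at most $1+2(1+\pi^2/6)<7$. Therefore $\sum_{w\in S'}\varphi_w\le7^r$, which gives (ii). For fixed $r$ and $P$, all choices above take time polynomial in $N$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:discrete}]
For $t>m$ both bounds follow from $x_t^*\le\|x\|_1/t$. For each power of two $t=2^{\lfloor\log m\rfloor-i}\ge1$ with $i\ge0$, allocate
\[
\mu_t=\frac m{2(i+1)^2}\ge\frac m{2\log^2(2N/t)}
\]
rows. These budgets add up to less than $m$. For (a), stack the matrices from Lemma \ref{lem:walk}. This gives the claim with $c_0=2c_1+5/2$. For (b), use Lemmas \ref{lem:one} and \ref{lem:char} with $r=\lceil2/\alpha\rceil$, and note that a product of characters is a character. For any other $t\le m$, use the largest power of two below $t$ and the monotonicity of $x_t^*$.
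\end{proof}

The next lemma converts these bounds into a comparison of norms.

\begin{lemma}\label{lem:norms}
Let $\rho=m/N\le1$ and $K\ge1$. Suppose that $x_t^*\le K(N/t)^\alpha\|x\|_1/\sqrt{tm}$ for all $t$.
\begin{enumerate}
\item[(i)] If $q<p<2$ and $0\le\alpha<1/p-1/2$, then $|x|_p\lesssim K\rho^{-\sigma-\alpha/(2/q-1)}|x|_q$.
\item[(ii)] If $\alpha=0$, then $|x|_2\le K\sqrt{\log2N}\,\rho^{-1/2}|x|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The assumption reads $x_t^*\le K\rho^{-1/2}(t/N)^{-1/2-\alpha}|x|_1$. Squaring and summing gives (ii).

For (i), normalise $|x|_q=1$, so that $|x|_1\le1$. Put $\delta=\rho^{1/(2/q-1)}$, so that $\rho^{-1/2}=\delta^{1/2-1/q}$. Since $p(1/2+\alpha)<1$,
\[
\frac1N\sum_{t\le\delta N}(x_t^*)^p\lesssim K^p\rho^{-p/2}\delta^{1-p/2-p\alpha}=K^p\delta^{1-p/q-p\alpha}.
\]
For $t>\delta N$ we have $x_t^*\le(t/N)^{-1/q}\le\delta^{-1/q}$. These indices therefore contribute at most $\delta^{1-p/q}$. Hence $|x|_p\lesssim K\delta^{1/p-1/q-\alpha}$, as claimed.
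\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:binary}]
Let $J\ge1$ and $J'=\lceil Js/(s-d\gamma)\rceil$. For $J\le j\le J'$, let $A_j$ be the matrix from Theorem \ref{thm:discrete}(a) with $2^{jd}$ columns and the budget
\[
m_j=\frac{2^{Jd}}{(j-J+1)^2}.
\]
We measure $f$ against the Walsh functions that span $\cS_{J+\kappa}$, and against $a\otimes\wal_h$ for all rows $a$ of the matrices $A_j$ and all $h\in H$. The latter functions take values in $\{0,\pm1\}$. Each is the average of the two binary masks obtained by replacing $0$ with $1$ and with $-1$.

In total there are at most $C_12^{Jd}$ masks. We take the largest $J$ with $C_12^{Jd}\le m$. If there is none, then $m$ is bounded and $\tilde f=0$ suffices. All masks lie in $\cS_{J'+\kappa+1}$, whose dimension is polynomial in $m$. So they are explicit.

The data determine $G_Jf$ and, by Lemma \ref{lem:scales}(ii), all the vectors $A_jx_{j,\nu}$. Choose
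\[
\tilde x_{j,\nu}\in\operatorname{argmin}\{|x|_q:\ A_jx=A_jx_{j,\nu}\},\qquad
\tilde f=G_Jf+\sum_{j=J}^{J'}\sum_\nu\tilde x_{j,\nu}\otimes\phi_\nu .
\]
The difference $e_{j,\nu}=x_{j,\nu}-\tilde x_{j,\nu}$ is a null vector of $A_j$, and $|e_{j,\nu}|_q\le2|x_{j,\nu}|_q\lesssim2^{-js}$. Lemma \ref{lem:scales} and the choice of $J'$ give
\begin{equation}\label{eq:error}
\|f-\tilde f\|_p\lesssim\sum_{j=J}^{J'}\sum_\nu|e_{j,\nu}|_p+\sum_{j>J'}2^{-j(s-d\gamma)}
\lesssim\sum_{j=J}^{J'}\sum_\nu|e_{j,\nu}|_p+2^{-Js}.
\end{equation}
Put $\rho_j=m_j2^{-jd}=2^{-(j-J)d}(j-J+1)^{-2}$. For every $\sigma'<s/d$,
\begin{equation}\label{eq:sum}
\sum_{j\ge J}2^{-js}\rho_j^{-\sigma'}=2^{-Js}\sum_{i\ge0}2^{-i(s-d\sigma')}(i+1)^{2\sigma'}\lesssim m^{-s/d}.
\end{equation}

If $p<2$, choose $0<\alpha<1/p-1/2$ so small that $\sigma'=\sigma+\alpha/(2/q-1)<s/d$. We have $(\log(2N/t))^{c_0}\lesssim(N/t)^\alpha$. Thus Lemma \ref{lem:norms}(i) applies with a constant $K$, and $|e_{j,\nu}|_p\lesssim2^{-js}\rho_j^{-\sigma'}$.

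If $p=2$, then $\sigma=1/2$. Since $j\le J'\lesssim\log m$, Lemma \ref{lem:norms}(ii) gives $|e_{j,\nu}|_2\lesssim(\log m)^{c_0+1/2}2^{-js}\rho_j^{-1/2}$.

In both cases \eqref{eq:error} and \eqref{eq:sum} complete the proof.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:char}]
For Walsh functions, repeat the previous proof with the matrices from Theorem \ref{thm:discrete}(b) for $G=\F_2^{jd}$. By \eqref{eq:factor}, every mask is now a Walsh function. If $p<2$, Lemma \ref{lem:norms}(i) applies with $K\lesssim(\log m)^C$. If $p=2$, recall that $N=2^{jd}$ is at most polynomial in $m$. For small $\alpha$ we may therefore apply Lemma \ref{lem:norms}(ii) with $K\lesssim m^{\varepsilon/2}$.

For Fourier coefficients we only need a substitute for Lemma \ref{lem:scales}. Let $V_j$ be the tensor product de la Vall\'ee Poussin operator on $\mathbb R^d/\Z^d$ whose multiplier equals $1$ on $[-2^j,2^j]^d$ and vanishes outside $[-2^{j+1},2^{j+1}]^d$. The difference $u_j=(V_{j+1}-V_j)f$ has degree at most $2^{j+2}$ in each variable. By the Jackson and Nikol'skii inequalities, $\|u_j\|_q\lesssim2^{-js}$ and $\|u_j\|_p\lesssim2^{-j(s-d\gamma)}$.

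Let $L_i$ be the least power of the $i$-th prime that is at least $2^{j+4}$. The grid $G=\prod_{i\le d}(L_i^{-1}\Z/\Z)$ is a cyclic group. Its order $N$ satisfies $2^{jd}\le N\lesssim2^{jd}$, and the prime factors of $N$ are bounded in terms of $d$. Let $x_j$ be the restriction of $u_j$ to $G$. With $\mathcal V$ the kernel of $V_{j+2}$, put $T_jx=N^{-1}\sum_{z\in G}x(z)\mathcal V(\cdot-z)$.

There is no aliasing, since $L_i>2^{j+2}+2^{j+3}$. Hence $T_jx_j=u_j$, and each discrete Fourier coefficient of $x_j$ is a known multiple of one Fourier coefficient of $f$. The Marcinkiewicz--Zygmund inequalities (see \cite[Section 2]{DTU}) give
\[
|x_j|_q\lesssim\|u_j\|_q,\qquad\|T_jx\|_p\lesssim|x|_p .
\]
Measure the $O(2^{Jd})$ coefficients that determine $V_Jf$. For $J\le j\le J'$, measure also those prescribed by Theorem \ref{thm:discrete}(b) with the budget $m_j$. Obtain $\tilde x_j$ by $\ell_q$-minimisation and set $\tilde f=V_Jf+\sum_jT_j\tilde x_j$. The estimates \eqref{eq:error} and \eqref{eq:sum} apply as before.
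\end{proof}

The first lower bound is classical. The second adapts Bourgain's subspace example for the Walsh system (see \cite{GMPT}). For Fourier samples with $q=1$ and $p$ close to $2$, a logarithmic gap was proved in \cite{Sie}.

\begin{proof}[Proof of the lower bounds in Theorems \ref{thm:binary} and \ref{thm:char}]
Take the least $j$ with $N=2^{jd}\ge2m$, and put $n=jd$. Fix a non-zero smooth function $\psi$ with compact support in $(0,1)^d$. For every vector $x\ne0$,
\[
\omega_\ell(x\otimes\psi,\tau)_q\lesssim\min\{1,2^j\tau\}^\ell|x|_q .
\]
Hence $f=c\,2^{-js}|x|_q^{-1}\,x\otimes\psi$ lies in $\B$ for a small constant $c$. If all measurements vanish on $f$, then $f$ and $-f$ give the same data, and the error is at least
\begin{equation}\label{eq:fool}
\|f\|_p\gtrsim m^{-s/d}|x|_p/|x|_q .
\end{equation}
For $m$ arbitrary real functionals, let $x$ be an extreme point of the set of vectors in $[-1,1]^N$ for which they vanish on $x\otimes\psi$. At least $N-m$ entries of $x$ equal $\pm1$. So $|x|_p/|x|_q\ge1/2$, which proves the bound in Theorem \ref{thm:binary}.

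Now let the measurements be Walsh functions, and write their indices as $\xi+2^jh$. The set $A\subset\F_2^n$ of those $\xi$ that do not occur has density at least $1/2$. We claim that it contains an affine subspace of size greater than $n/3$.

Suppose that $A_i\subset A$ is a union of cosets of an $i$-dimensional subspace $W_i$ and has density $\delta_i\ge2^{1-2^{i+1}}$. This holds for $A_0=A$. If $2^i\le n/3$, then $\delta_i\ge2^{i+1-n}$. The density of $A_i\cap(A_i+v)$ has mean $\delta_i^2$ over all $v$, and the vectors $v\in W_i$ contribute $2^{i-n}\delta_i\le\delta_i^2/2$ to this mean. So some $v\notin W_i$ gives a set $A_{i+1}=A_i\cap(A_i+v)$ of density at least $\delta_i^2/2$. The claim follows by induction.

Let $\xi_0+W\subset A$ with $|W|>n/3$, and take $x=\chi_{\xi_0}\mathbf 1_{W^\perp}$. Then $x$ is orthogonal to $\chi_\xi$ unless $\xi\in\xi_0+W$. By \eqref{eq:tensor} and \eqref{eq:factor}, all measurements vanish on $x\otimes\psi$. Since $|x|_p/|x|_q=|W|^{1/q-1/p}$ and $n\ge\log m$, the bound follows from \eqref{eq:fool}.
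\end{proof}

\section{Consequences}

Consider first images of bounded variation on the unit square, so that $d=2$ and $s=q=1$. Condition \eqref{eq:range} holds for every $1<p<2$. Theorem \ref{thm:binary} gives $m$ explicit binary masks with the optimal $L^p$ error $O(m^{-1/2})$, and the reconstruction consists of linear programs. The $m$ coarsest masks only give the order $m^{1/2-1/p}$.

We next state the finite-dimensional consequences. For $1<p\le2$, the smallest possible value of $\sup\|x\|_p/\|x\|_1$ on a subspace of codimension $m<N$ has order $\min\{1,\log(2N/m)/m\}^{1-1/p}$; see \cite{GG,Vyb}.

\begin{corollary}\label{cor:section}
Let $N$ be a power of two and $1\le m\le N$. The null vectors of the matrix in Theorem \ref{thm:discrete}(a) satisfy
\[
\|x\|_p\le C_p\Big(\log\frac{2N}m\Big)^{c_0}\frac{\|x\|_1}{m^{1-1/p}}\quad(1<p<2),\qquad
\|x\|_2\le C(\log2N)^{c_0+1/2}\frac{\|x\|_1}{\sqrt m}.
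\]
In particular, there are explicit subspaces of $\ell_1^N$ with dimension at least $N/2$ and Euclidean distortion $(\log 2N)^{O(1)}$.
\end{corollary}

\begin{proof}
The second bound is Lemma \ref{lem:norms}(ii). For the first, the indices $t>m$ contribute at most $m^{1-p}\|x\|_1^p$ to $\|x\|_p^p$. For $t\le m$, use $\log(2N/t)\le\log(2N/m)\log(2m/t)$ and $\sum_{t\le m}t^{-p/2}(\log(2m/t))^{c_0p}\lesssim m^{1-p/2}$.
\end{proof}

\begin{corollary}
Let $N$ be a power of two, $1\le k\le N$ and $\varepsilon>0$. There is an explicit $\pm1$ matrix with $O(k(\log2N)^{2c_0+1})$ rows, and there are explicit sets of $O_\varepsilon(kN^\varepsilon)$ rows of the discrete Fourier matrix and of the Hadamard matrix, with the following property. For every $x$, every minimiser $\tilde x$ of the $\ell_1$ norm among the vectors with the same measurements as $x$ satisfies
\[
\|x-\tilde x\|_2\le k^{-1/2}\min\{\|x-y\|_1:\ y\text{ is $k$-sparse}\}.
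\]
\end{corollary}

\begin{proof}
If the stated number of rows exceeds $N$, take a full Hadamard or Fourier matrix. Otherwise, Theorem \ref{thm:discrete} and Lemma \ref{lem:norms}(ii) give matrices of the stated sizes whose null vectors satisfy $\|e\|_2\le\|e\|_1/(4\sqrt k)$. Rows that contain zeros are split into two $\pm1$ rows as before.

The rest is the argument of \cite{KT}. Let $e=\tilde x-x$, and let $S$ index the $k$ largest entries of $x$. Then $\|e_S\|_1\le\sqrt k\|e\|_2\le\|e\|_1/4$. Minimality gives $\|e\|_1\le2\|e_S\|_1+2\|x_{S^c}\|_1$. Hence $\|e\|_1\le4\|x_{S^c}\|_1$, and the claim follows.
\end{proof}

\section{Conclusion}

For $p<2$ and every smoothness above the threshold in \eqref{eq:range}, explicit binary masks are as efficient, up to a constant, as arbitrary linear measurements. Restricting the masks to Walsh functions costs a power of the logarithm, and explicit Walsh and Fourier patterns lose no more than such a power.

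We have not determined the best exponent of that logarithm, and we have not removed the loss at $p=2$. Removing it would amount to an explicit form of Kashin's theorem. The results concern exact data, and the constants in the constructions are far too large for practical use.

\end{document}
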